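\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\Ot}{\tilde O}
\newcommand{\OR}{\mathrm{or}}
\newcommand{\AND}{\mathrm{and}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\calN}{\mathcal{N}}

\title{Stable Marriage in Sublinear Parallel Time\\
via Smoothed Comparator Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the parallel complexity of the stable marriage problem.
We give a deterministic algorithm that computes the man-optimal stable
matching in $\Ot(m^{1/3})$ time with polynomially many processors,
where $m$ is the total length of the preference lists. For $n$ men and
$n$ women the time is $\Ot(n^{2/3})$. The best earlier bound known to
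us, obtained by Feder, Megiddo, and Plotkin in 1994, is $\Ot(m^{1/2})$,
which is $\Ot(n)$ for complete lists. Our main technique is a numerical
relaxation of the market that simulates $T$ rounds of deferred
acceptance, or any comparator circuit of depth $T$, in $\Ot(\sqrt T)$
time. With randomization, the $\Ot(m^{1/3})$ bound carries over to
Pareto-stable matchings in markets with indifferences.
\end{abstract}

\section{Introduction}

In the stable marriage problem of Gale and Shapley~\cite{GS62}, each man
ranks some of the women and each woman ranks some of the men. A matching
of mutually acceptable pairs is \emph{stable} if no man and woman would
both rather be with each other. With strict preferences, the deferred
acceptance algorithm finds the \emph{man-optimal} stable matching, and no
coalition of men can all gain by lying to it~\cite{DF81}. Its running
time is linear in the total length $m$ of the lists. It parallelizes
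badly, however. With $n$ agents on each side it may need order $n^2$
rounds even if all free men propose simultaneously, since one rejection
can start a very long chain of further rejections.

Whether this sequential behavior is inherent is one of the open problems
in the book of Gusfield and Irving~\cite{GI89}. Mayr and
Subramanian~\cite{MS92,Sub94} show that stable marriage is complete for
the class CC of problems that reduce to the evaluation of comparator
circuits. This class is conjectured not to be contained in
NC~\cite{CFL14}, so polylogarithmic time is not expected. Feder, Megiddo,
and Plotkin~\cite{FMP00} use an interior point method to find a stable
matching in $\Ot(\sqrt m)$ time with polynomially many processors, where
$\Ot$ hides polylogarithmic factors. We know of no later improvement.
Their bound is sublinear in the size of the input, but for complete lists
it is not sublinear in the number of agents.

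We remark that our concern is with exact stability on worst-case
instances. Truncating deferred acceptance is fast on short lists, but it
leaves some blocking pairs~\cite{FKPS10}. We also remark that, as
in~\cite{FMP00}, the resource we bound is parallel time. The number of
processors is a large polynomial, and we do not try to reduce it.

In this paper we compute the man-optimal stable matching in deterministic
parallel time $\Ot(m^{1/3})$, and hence $\Ot(n^{2/3})$
(Theorem~\ref{thm:marriage}). Along the way we show that comparator
circuits of depth $T$ can be evaluated in time $\Ot(\sqrt T)$
(Theorem~\ref{thm:circuit}). This yields an $\Ot(\sqrt n)$ bound for the
lexicographically first maximal matching of a bipartite graph.

\paragraph{A numerical relaxation of the market.}

Our point of departure is the work of Domani\c{c}, Lam, and
Plaxton~\cite{DLP17b}. They study an ordinal market by embedding it in a
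market with real-valued transfers, the generalized assignment game of
Demange and Gale~\cite{DG85}. A large multiplier keeps the transfers from
overturning any ordinal comparison. We follow the same plan with a
different embedding, and for us the size of the multiplier determines the
running time.

Deferred acceptance can be written as a network of comparators, each of
which outputs the maximum and the minimum of two bits~\cite{Sub94}. We
replace each comparator by a smooth function that errs by at most a
constant, and we multiply the input bits by a large number. One might
expect a circuit of depth $T$ to accumulate an error of order $T$.
Lemma~\ref{lem:distortion} shows by an entropy argument that the error is
only $\Ot(\sqrt T)$, so a multiplier of that size suffices.
Lemma~\ref{lem:refine} shows that when every input changes by a small
constant, the whole smooth circuit can be updated in polylogarithmic
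time. We can therefore raise the inputs to their full size in
$\Ot(\sqrt T)$ steps.

On its own this only recovers the bound of~\cite{FMP00}, because $T$ can
be of order $m$. But a long run must have few proposals in progress at a
time. We add about $k$ artificial proposers, arranged so that
$\Ot(m/k)$ rounds suffice (Lemma~\ref{lem:cover}). We then show that the
entire effect of one proposer, including the order in which the remaining
events take place, can be undone in polylogarithmic time
(Theorem~\ref{thm:removal}). The total time is $\Ot(\sqrt{m/k}+k)$, and
we take $k\approx m^{1/3}$.

Several ingredients have precedents. Smoothing a minimum is standard for
complementarity problems~\cite{CH93} and is closely related to the path
followed in~\cite{FMP00}. Entropy is used to bound gradients of random
walk distributions in~\cite{BDKY15}. Solving a long recurrence by
repeated global corrections is the idea of parallel-in-time
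integration~\cite{LMT01}, and Newton steps confined to a box appear
in~\cite{CMTV17}. The cycles in Sect.~\ref{sec:removal} are a network
form of the rotations of Irving and Leather~\cite{IL86}, and we order
them by adapting parallel lexicographic search in acyclic
graphs~\cite{TK95}.

\paragraph{Extending to markets with indifferences.}

When ties are allowed, a natural goal is a \emph{Pareto-stable} matching,
one that is weakly stable and Pareto-optimal for the two sides
together~\cite{EE17,Sot11}. Pareto-stable mechanisms that are group
strategyproof for the men are given in~\cite{DLP17b}, and Kawase and
Sato~\cite{KS26} extend them to firms with gross substitutes preferences.
These mechanisms are sequential. If only the women have ties, we obtain
such a mechanism that runs in deterministic parallel time
$\Ot(m^{1/3})$. With ties on both sides we obtain a Pareto-stable
matching in the same time by a randomized algorithm, but without
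strategyproofness. We leave open whether the mechanism of~\cite{DLP17b}
admits a comparable bound when the men have ties.

\paragraph{Organization of this paper.}

Sect.~\ref{sec:networks} defines comparator networks and circuits.
Sect.~\ref{sec:marriage} associates a network with a market and develops
the three parts of the algorithm. Sect.~\ref{sec:implementation} puts
them together. App.~\ref{app:refine} contains the proof of
Lemma~\ref{lem:refine}, and App.~\ref{app:ties} treats indifferences.

\section{Comparator Networks}\label{sec:networks}

All of our algorithms run on a PRAM with polynomially many processors,
and all arithmetic is carried out on bits. We call a computation
\emph{fast} if it takes polylogarithmic time. The following are well
known to be fast~\cite{KR90}: sorting, reachability in directed graphs,
listing the path defined by a successor function, and exact
multiplication of polynomially many rational matrices.

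A \emph{comparator network} consists of a finite set $W$ of \emph{wires}
and a set of \emph{gates}. Each gate $g$ has two distinct input wires and
two distinct output wires, denoted $\OR(g)$ and $\AND(g)$. Each wire is
an input of at most one gate and an output of at most one gate. Cycles
are allowed. A wire that is not an output is an \emph{entry}, and a wire
that is not an input is an \emph{exit}. We write $Z$ for the set of
exits.

Let $X$ be a set of entries, which we call \emph{sources}. For
$S\subseteq W$, define
\[
F_X(S)=X\cup\{\OR(g): \text{some input of $g$ is in $S$}\}
        \cup\{\AND(g): \text{both inputs of $g$ are in $S$}\}.
\]
We say that $S$ \emph{justifies} the wires in $F_X(S)$. The map $F_X$ is
monotone. Every gate has as many outputs in $F_X(S)$ as it has inputs in
$S$, so
\begin{equation}\label{eq:conserve}
|F_X(S)|=|X|+|S|-|S\cap Z|.
\end{equation}
A set $S$ is \emph{closed} if $F_X(S)\subseteq S$. The \emph{closure}
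$\cl(X)$ is the least closed set.

A \emph{schedule for $X$} is a sequence of distinct wires, each justified
by the set of wires before it. We use the same symbol for a schedule and
its set of wires. Every closed set contains every schedule, and a
schedule that cannot be extended is closed. Hence $\cl(X)$ can be
arranged as a schedule. If $S$ is a schedule, then $S\subseteq F_X(S)$,
and appending $F_X(S)\setminus S$ in any order gives a schedule. We call
one application of $F_X$ a \emph{round}.

A \emph{comparator circuit} has $w\ge2$ \emph{lines}, each carrying a
real number, and $T$ \emph{layers}. A layer applies gates to some
disjoint pairs of lines, replacing $(a,b)$ by
$(\max\{a,b\},\min\{a,b\})$, and then permutes the lines. The
\emph{values} of the circuit are its inputs and the numbers on its lines
after each layer.

\section{Stable Marriage in Parallel}\label{sec:marriage}

In this section all preferences are strict. We discard pairs that are not
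mutually acceptable, and then agents whose lists are empty. At most $m$
pairs remain.

\subsection{The Associated Comparator Network}

We use the encoding of Subramanian~\cite{Sub94}. For each man we create a
sequence of wires. It has one wire $\alpha_e$ for each pair $e$ on his
list, from best to worst, followed by an exit. For each woman we likewise
create wires $\beta_e$ followed by an exit. For each pair $e$ we create a
gate with inputs $\alpha_e$ and $\beta_e$. Its and-output is the wire
after $\alpha_e$ in the man's sequence, and its or-output is the wire
after $\beta_e$ in the woman's sequence. The set $X$ of sources consists
of the first wire of every man. The network has at most $4m$ wires.

For $e=(i,j)$, the wire $\alpha_e$ records that $i$ has proposed to $j$,
and $\beta_e$ records that $j$ has received a proposal from a man she
prefers to $i$.

\begin{lemma}[Man-optimality]\label{lem:encoding}
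The pairs $e$ with $\alpha_e\in\cl(X)$ and $\beta_e\notin\cl(X)$ form the
man-optimal stable matching.
\end{lemma}

\begin{proof}
Run deferred acceptance one proposal at a time, and build a sequence of
wires. When a proposal is made along $e$, append $\alpha_e$ and then, in
order, those wires after $\beta_e$ in the woman's sequence that are not
yet present. When a man is rejected by the last woman on his list, append
his exit. A man moves past a pair $e$ only when $\alpha_e$ and $\beta_e$
are both present, so the sequence is a schedule. At termination, every
man has moved past every such pair, so the schedule is closed and equals
$\cl(X)$. The pairs in the statement are the proposals that were never
rejected, and these form the man-optimal stable matching~\cite{GS62}.
\end{proof}

\subsection{Simulating Many Rounds}\label{sec:simulate}

This subsection concerns comparator circuits. We first bound the effect
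of smoothing (Lemma~\ref{lem:distortion}) and state an update procedure
for the smooth circuit (Lemma~\ref{lem:refine}). We then evaluate
circuits (Theorem~\ref{thm:circuit}) and apply the result to networks
(Lemma~\ref{lem:rounds}).

For $0<\eta\le1$, let
\[
\varphi_\eta(d)=|d|+\frac{\eta^2}{\eta+|d|},
\]
and let $\varphi_0(d)=|d|$. The \emph{$\eta$-circuit} is obtained by
replacing every gate with the map
\[
(a,b)\mapsto\left(\frac{a+b+\varphi_\eta(a-b)}2,\
                  \frac{a+b-\varphi_\eta(a-b)}2\right).
\]
The $0$-circuit is the given circuit, and we call the $1$-circuit the
\emph{smooth circuit}. The function $\varphi$ is continuous in
$(d,\eta)$, and it is continuously differentiable for $\eta>0$. With
$u=\eta/(\eta+|d|)\in(0,1]$, we have
\[
\frac{\partial\varphi}{\partial d}=\sgn(d)(1-u^2)
\qquad\text{and}\qquad
\frac{\partial\varphi}{\partial\eta}=u(2-u).
\]
Put $c=1-(\partial\varphi/\partial d)^2=u^2(2-u^2)$. Since
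$(2-u)^2\le2(2-u^2)$ on $[0,1]$,
\begin{equation}\label{eq:inject}
0\le\frac{\partial\varphi}{\partial\eta}\le\sqrt{2c}.
\end{equation}
The Jacobian of a gate is
\[
\begin{pmatrix}\theta&1-\theta\\1-\theta&\theta\end{pmatrix},
\qquad
\theta=\frac12\Big(1+\frac{\partial\varphi}{\partial d}\Big)\in(0,1),
\qquad 4\theta(1-\theta)=c.
\]
So the Jacobian of every layer is doubly stochastic. In particular, if
every input changes by at most $\delta$, then every value changes by at
most $\delta$.

\begin{lemma}[Distortion]\label{lem:distortion}
On any real input, each value of the smooth circuit differs from the
corresponding value of the given circuit by at most $\sqrt{2T\ln w}$.
\end{lemma}

\begin{proof}
Fix a line and a layer, and let $z(\eta)$ be the value of the
$\eta$-circuit there. As $z$ is continuous on $[0,1]$, it suffices to
show that $|z'(\eta)|\le\sqrt{2T\ln w}$ for $\eta>0$.

For each stage of the circuit up to that of $z$, let $h\in\mathbb R^w$ be
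the gradient of $z$ with respect to the values at that stage. At the
stage of $z$ it is a unit coordinate vector. The Jacobians are doubly
stochastic, so $h$ is a probability vector at every stage. For a gate $g$
in these layers, let $h_g^+$ and $h_g^-$ be the coordinates of $h$ at its
two outputs, and let
\[
H_g=h_g^++h_g^-,\qquad \Delta_g=h_g^+-h_g^-.
\]
Gates with $H_g=0$ contribute nothing and are omitted from the sums
below. Let $c_g$ and $\theta_g$ be the values of $c$ and $\theta$ at $g$.
The chain rule and~\eqref{eq:inject} give
\begin{equation}\label{eq:chain}
|z'(\eta)|\le\frac12\sum_g\sqrt{2c_g}\,|\Delta_g|
\le\frac1{\sqrt2}\Big(\sum_g\frac{c_g\Delta_g^2}{H_g}\Big)^{1/2}
\Big(\sum_gH_g\Big)^{1/2}.
\end{equation}
Each layer contributes at most $1$ to $\sum_gH_g$, so this sum is at most
$T$.

To bound the other sum, we follow the entropy of $h$ backward through the
circuit. The coordinates of $h$ at the inputs of $g$ are
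$\theta_gh_g^++(1-\theta_g)h_g^-$ and $(1-\theta_g)h_g^++\theta_gh_g^-$.
The function $x\ln x-x^2/(2H_g)$ is convex on $[0,H_g]$. Applying
Jensen's inequality to both of these averages, we find that passing
backward through $g$ lowers $\sum_ih_i\ln h_i$ by at least
\[
2\cdot\frac{\theta_g(1-\theta_g)\Delta_g^2}{2H_g}
=\frac{c_g\Delta_g^2}{4H_g}.
\]
The quantity $\sum_ih_i\ln h_i$ starts at $0$ and is never below
$-\ln w$. Hence $\sum_gc_g\Delta_g^2/H_g\le4\ln w$, and the lemma follows
from~\eqref{eq:chain}.
\end{proof}

Call a rational number \emph{short} if its numerator and denominator are
bounded by a fixed polynomial in $wT$. An \emph{$\varepsilon$-estimate}
for an input $x$ is a list of short numbers, one for each value of the
smooth circuit on $x$, each within $\varepsilon$ of that value. The next
lemma is proved in App.~\ref{app:refine}.

\begin{lemma}[Refinement]\label{lem:refine}
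There is a fast algorithm that, given a vector $x$ of short numbers and a
$\frac1{24}$-estimate for $x$, computes a $\frac1{100}$-estimate for $x$
whose entries are multiples of $\frac1{1000}$.
\end{lemma}

\begin{theorem}\label{thm:circuit}
All values of a comparator circuit with $w$ lines and $T$ layers on a
given Boolean input can be computed in parallel time
$\sqrt T\log^{O(1)}(wT)$.
\end{theorem}

\begin{proof}
A $\frac1{100}$-estimate for an input is a $\frac1{24}$-estimate for any
input within $\ell_\infty$ distance $\frac1{50}$. So, given a
$\frac1{100}$-estimate for the zero input, we can obtain one for a short
input $x$ by moving along the segment from $0$ to $x$. This takes
$O(1+\|x\|_\infty)$ applications of Lemma~\ref{lem:refine}.

We first compute a $\frac1{100}$-estimate for the zero input. For one
layer this is immediate. Otherwise, split the circuit into two halves and
treat both recursively and in parallel, each on the zero input. Let $y$
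be the estimated output of the first half. On the zero input all values
of the given circuit are zero, so Lemma~\ref{lem:distortion} gives
$\|y\|_\infty=O(\sqrt{T\log w})$. Move the input of the second half from
$0$ to $y$. The two estimates together form a $\frac2{100}$-estimate for
the whole circuit, and we apply Lemma~\ref{lem:refine} once more. The
number of successive applications of the lemma is a geometric sum over
the levels of the recursion, and it is $O(\sqrt{T\log w})$.

Now let $x$ be the Boolean input, and choose an integer
$B\ge\sqrt{2T\ln w}$ with $B=O(\sqrt{T\log w})$. Move the input from $0$
to $3Bx$ in $O(B)$ steps. On the input $3Bx$, every value of the given
circuit is $3B$ times its value on $x$. By Lemma~\ref{lem:distortion},
our estimates are within $B+\frac1{100}$ of these numbers. Comparing them
with $3B/2$ recovers all values on $x$.
\end{proof}

\begin{lemma}\label{lem:rounds}
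Given a network with $M$ wires, a set $S$ of wires, and $T=O(M)$, the
sets $F_X^t(S)$ for $0\le t\le T$ can be computed in parallel time
$\sqrt T\log^{O(1)}M$.
\end{lemma}

\begin{proof}
Build a circuit with a line $(y,t)$ for each wire $y$ and each
$0\le t\le T$. The input on $(y,0)$ is $1$ if $y\in S$, the input on
$(y,t)$ for $t\ge1$ is $1$ if $y\in X$, and all other inputs are $0$. For
each gate $g$ with inputs $a$ and $b$, layer $t$ compares the lines
$(a,t-1)$ and $(b,t-1)$. It then exchanges the maximum with the content
of $(\OR(g),t)$ and the minimum with the content of $(\AND(g),t)$. After
layer $t$, the lines $(\cdot,t)$ carry the indicator vector of
$F_X^t(S)$. Apply Theorem~\ref{thm:circuit}.
\end{proof}

\subsection{Removing a Source}\label{sec:removal}

In this subsection we update a schedule after one source is switched off.
We first obtain a weaker object, in which some cycles of wires justify
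themselves (Lemma~\ref{lem:erase}). We then splice in the cycles that the
remaining sources really reach, and discard the others
(Lemma~\ref{lem:splice}).

Let $S$ be a set of wires and let $y$ be an input of a gate $g$. Define
$\nxt_S(y)$ to be $\AND(g)$ if the other input of $g$ is in $S$, and
$\OR(g)$ otherwise. Thus $S\cup\{y\}$ justifies $\nxt_S(y)$. A
\emph{rotation at $S$} is a cycle of the map $\nxt_S$ that is disjoint
from $S$. A rotation never contains both inputs of a gate $g$, since both
would be mapped to $\OR(g)$.

An \emph{extended schedule for $X$} is a sequence of disjoint
\emph{blocks}. If $S$ denotes the union of the earlier blocks, then each
block is either a wire of $F_X(S)$, called a \emph{single}, or a rotation
at $S$.

\begin{lemma}\label{lem:erase}
Let $s\in X$ and $X'=X\setminus\{s\}$. There is a fast algorithm that,
given a schedule $P$ for $X$, computes an extended schedule
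$C\subseteq P$ for $X'$ such that $F_{X'}(C)\cap P\subseteq C$.
\end{lemma}

\begin{proof}
Let $P=(y_1,\dots,y_N)$ and $P_\tau=\{y_1,\dots,y_\tau\}$. Let $Q_\tau$
be the path that starts at $s$ and follows $\nxt_{P_\tau}$ for as long as
it stays in $P_\tau$. If $s\notin P_\tau$, the path is empty. Put
$C_\tau=P_\tau\setminus Q_\tau$ and $C=C_N$.

If $y$ and $\nxt_{P_\tau}(y)$ both lie in $P_\tau$, then the latter comes
later in $P$. If it is an and-output, it comes later than both inputs of
its gate. Hence $Q_\tau$ is increasing in the order of $P$, and it
contains at most one input of each gate. A subset of $P$ can justify a
wire of $Q_N$ other than $s$ only if it contains the preceding wire of
$Q_N$. Moreover, $s$ is an entry outside $X'$. This proves that
$F_{X'}(C)\cap P\subseteq C$.

We now show that $C_{\tau-1}\subseteq C_\tau$ and arrange the difference
as blocks. Write $Q_{\tau-1}=(q_0,\dots,q_r)$. Let $p$ be the wire that
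would continue this path. That is, $p=s$ if the path is empty, and
$p=\nxt_{P_{\tau-1}}(q_r)$ otherwise. (If $q_r$ is an exit, then $p$ is
undefined and differs from every wire.) We make two observations.
\begin{enumerate}
\item The maps $\nxt_{C_{\tau-1}}$ and $\nxt_{P_{\tau-1}}$ agree on
$Q_{\tau-1}$, because this path has at most one input of each gate.
\item If $y_\tau\ne p$, then $y_\tau\in F_{X'}(C_{\tau-1})$. Indeed,
$y_\tau\ne s$, so the claim is clear unless $y_\tau$ is an output of a
gate $g$ with an input $q_i$ on the path. In that case
$\nxt_{P_{\tau-1}}(q_i)$ lies in $P_{\tau-1}$ or equals $p$, so it is not
$y_\tau$. Thus $P_{\tau-1}$ justifies both outputs of $g$. It follows
that the other input of $g$ lies in $C_{\tau-1}$ and that
$y_\tau=\OR(g)$.
\end{enumerate}
We consider two cases.

Case 1: No gate has both $y_\tau$ and a wire of $Q_{\tau-1}$ as inputs.
Then $\nxt_{P_\tau}$ and $\nxt_{P_{\tau-1}}$ agree on $Q_{\tau-1}$. If
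$y_\tau=p$, the path grows by $y_\tau$, and $C_\tau=C_{\tau-1}$.
Otherwise the path is unchanged, and by the second observation we may
append $y_\tau$ as a single.

Case 2: Some gate $g$ has inputs $y_\tau$ and $q_i$. Then
$\nxt_{P_\tau}(q_i)=\AND(g)\notin P_\tau$. So $Q_\tau=(q_0,\dots,q_i)$,
and the wires added to $C_{\tau-1}$ are $y_\tau,q_{i+1},\dots,q_r$. We
have $\nxt_{C_{\tau-1}}(y_\tau)=\OR(g)=\nxt_{P_{\tau-1}}(q_i)$. Together
with the first observation, this shows that $\nxt_{C_{\tau-1}}$ maps each
added wire to the following one, and maps the last to $p$. If $y_\tau=p$,
the added wires form a rotation at $C_{\tau-1}$. Otherwise, by the second
observation, we may append them in order as singles.

All paths $Q_\tau$ can be listed independently, and the blocks for step
$\tau$ are read off from $Q_{\tau-1}$. So the algorithm is fast.
\end{proof}

\begin{lemma}\label{lem:splice}
There is a fast algorithm that, given an extended schedule $C$ for $X$,
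computes a schedule $P\subseteq C$ for $X$ such that
$F_X(P)\cap C\subseteq P$.
\end{lemma}

\begin{proof}
If both inputs of a gate lie in $C$, they lie in different blocks. We
call the input in the earlier block the \emph{first} input and the other
the \emph{second}. If only one input lies in $C$, we call it the first.
For a wire of $C\setminus X$, define its \emph{parent} to be the first
input of its gate if the wire is an or-output, and the second input if it
is an and-output. By the definition of $\nxt$, each wire of a rotation is
the parent of its successor on that rotation, and of no other wire. Hence
the parent of a single is an earlier single.

A wire $y\in C$ \emph{calls} a rotation $R$ if $y$ is the second input of
a gate $g$ whose first input lies in $R$. In this case $\OR(g)\in R$, and
$R$ precedes the block of $y$. We define $P$ by a sequential procedure
that \emph{visits} the singles in order. To visit a wire $y$, append it
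to $P$. Then, if $y$ calls a rotation $R$ through a gate $g$ and $R$ has
not been opened, \emph{open} $R$ and visit its wires in cyclic order,
starting at $\OR(g)$.

Calls lead to strictly earlier blocks. So a rotation called by $y$ is
never in progress when $y$ is appended, and it is complete when the visit
of $y$ ends.

We check that $P$ is a schedule. The first wire visited in a rotation is
an or-output, and it is justified by its caller. Any other wire
$y\notin X$ is appended after the visit of its parent has ended. This
suffices if $y$ is an or-output. Suppose that $y=\AND(g)$, and let $a$ be
the first input of $g$. If $a$ lies in a rotation, then the parent of $y$
calls this rotation, so it is complete. If $a$ is a single, it precedes
the single whose visit is in progress. In both cases $a$ has been
appended.

Next, suppose that $P$ justifies some $y\in C\setminus P$. Then $y$ and
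its parent lie in a rotation $R$ that was never opened. So $y$ is an
or-output, and the second input of its gate lies in $P$. That input calls
$R$, a contradiction.

It remains to compute $P$ in parallel. We say that a rotation $R'$
\emph{leads to} $R$ if $R'=R$, or if some wire of $R'$ calls a rotation
that leads to $R$. This relation is computed by reachability. Once a
rotation is complete, so is every rotation to which it leads. The opened
rotations are therefore those to which a rotation called by a single
leads. Fix such an $R$. Let $b_1$ be the first single that calls a
rotation leading to $R$. If $b_j$ calls $R_j\ne R$, list $R_j$ in the
cyclic order determined by $b_j$, and let $b_{j+1}$ be the first wire in
this list that calls a rotation leading to $R$. The sequence ends with a
wire that calls $R$.

We claim that each $b_j$ opens the rotation $R_j$ that it calls, and that
$R$ is still unopened when $b_j$ is appended. By induction, $R$ is
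unopened when the procedure starts on the list containing $b_j$. The
wires before $b_j$ in that list open only rotations that do not lead to
$R$. So $R$ is still unopened when $b_j$ is appended, and $R_j$ is not
complete. It is not in progress either, so $b_j$ opens it.

Give each wire $y\in R$ a key that consists of the positions of
$b_1,b_2,\dots$, and finally $y$, in their respective lists. Give each
single its position among the singles as its key. By the claim, $P$ is
sorted lexicographically by key, with a key preceding its extensions. For
fixed $R$, the wire $b_{j+1}$ is a function of $b_j$ with a fast
algorithm. So computing and sorting all the keys is fast.
\end{proof}

\begin{theorem}[Removal]\label{thm:removal}
Let $s\in X$ and $X_0\subseteq X\setminus\{s\}$. There is a fast
algorithm that, given a schedule for $X$ containing $\cl(X_0)$, computes
a schedule for $X\setminus\{s\}$ containing $\cl(X_0)$.
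\end{theorem}

\begin{proof}
Let $P$ be the given schedule and $X'=X\setminus\{s\}$. Apply
Lemma~\ref{lem:erase} to obtain $C$, and then Lemma~\ref{lem:splice} to
obtain a schedule $P'\subseteq C$ for $X'$. Since
$F_{X'}(P')\cap P\subseteq F_{X'}(C)\cap P\subseteq C$, we have
$F_{X'}(P')\cap P\subseteq P'$. Arrange $\cl(X_0)$ as a schedule for
$X_0$. All of its wires lie in $P$, so by induction along this schedule
they all lie in $P'$.
\end{proof}

\subsection{Adding Sources}

We now add a small number of sources in such a way that few rounds
produce a schedule containing the closure.

Let $\calN$ be a network with wire set $W$. We \emph{attach a lane} to
distinct wires $y_1,\dots,y_r\in W$ as follows. Create a new entry
$\ell_0$. For each $j$, create a gate with inputs $\ell_{j-1}$ and $y_j$.
Its and-output is a new wire $\ell_j$. Its or-output is a new wire,
called a \emph{copy} of $y_j$, which replaces $y_j$ as an input of the
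gate that $y_j$ fed until now. (If there was no such gate, the copy is an
exit.) We call $\ell_0,\dots,\ell_r$ the \emph{lane wires}, $\ell_0$ the
\emph{start} of the lane, and the exit $\ell_r$ its \emph{end}.

If several lanes are attached to $y$, then $y$ reaches its original gate
through a chain of copies, the newest first. If no start is a source,
then no lane wire is in the closure, and each new gate merely passes a
signal along such a chain. The closure then consists of the original
closure and all copies of its wires.

\begin{lemma}[Covering]\label{lem:cover}
Let $\calN$ be a network with $M\ge2$ wires and source set $X$. In
parallel time $\Ot(M^{1/3})$ we can attach $O(M^{1/3}\log M)$ lanes,
obtaining a network $\calN^*$ with at most $7M$ wires and a set $L$ of
starts, and compute a schedule for $X\cup L$ in $\calN^*$ that contains
the closure of $X$ in $\calN^*$.
\end{lemma}

\begin{proof}
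Let $k=\lceil M^{1/3}\rceil$. In $\calN$, the sets $F_X^t(W)$ decrease
with $t$, so one of the first $\lceil M/k\rceil$ rounds removes at most
$k$ wires. Using Lemma~\ref{lem:rounds}, we thus find a closed set $U$
with $|U|-|F_X(U)|\le k$. We have $\cl(X)\subseteq F_X(U)\subseteq U$,
and~\eqref{eq:conserve} gives
\begin{equation}\label{eq:exits}
|U\cap Z|\le|X|+k.
\end{equation}

We attach lanes only to wires of $U$. Let $L$ be the current set of
starts, and let $F$ denote $F_{X\cup L}$ in the current network. The
wires of $U$, their copies, and the lane wires form a closed set of this
network. Hence, by~\eqref{eq:exits}, any schedule $S$ contains at most
$|X|+k$ exits other than ends of lanes. Call a lane \emph{finished} if
its end lies in $S$, and let $\nu$ be the number of unfinished lanes.
Since $S\subseteq F(S)$, equation~\eqref{eq:conserve} gives
\begin{equation}\label{eq:live}
|F(S)\setminus S|\ge(|X|+|L|)-(|X|+k)-(|L|-\nu)=\nu-k.
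\end{equation}

Start with the empty schedule $S$. While the set $Y=U\setminus S$ has
more than $8k$ wires, perform the following \emph{phase}. Split $Y$ as
evenly as possible into $8k$ parts, and attach a lane to each part. The
sequence $S$ remains a schedule, because it contains no wire of $Y$. Then
extend $S$ round by round until $|F(S)\setminus S|\le k$.

At the end of the phase, \eqref{eq:live} shows that at most $2k$ lanes
are unfinished. If a lane of this phase is finished, then all wires of
its part lie in $S$, since its end is reached through a chain of
and-outputs. So the new size of $U\setminus S$ is at most
\[
2k\left\lceil\frac{|Y|}{8k}\right\rceil\le\frac{|Y|}4+2k\le\frac{|Y|}2 .
\]
There are therefore at most $\log_2M$ phases.

When $|Y|\le8k$, attach a separate lane to each wire of $Y$, and extend
$S$ in three steps, skipping wires that are already present. First append
all starts. Then append the copies of each $y\in U$ in the order of their
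chain. The first copy is justified by $y$ if $y\notin Y$, and by its new
start if $y\in Y$. Each later copy is justified by the one before it. Now
each gate of $\calN$ has a scheduled wire in place of each of its inputs
from $U$. So we can finally append all wires of the set $F_X(U)$ computed
in $\calN$. The resulting schedule contains the closure of $X$ in $\calN$
and all copies of its wires, as required.

The successive sets $Y$ have total size at most $2M$, and a lane attached
to $r\ge1$ wires adds $2r+1\le3r$ wires. So the network never has more
than $7M$ wires. Each round of a phase adds more than $k$ wires to $S$,
so a phase has at most $7M/k$ rounds. By Lemma~\ref{lem:rounds}, it takes
time $\Ot(\sqrt{M/k})=\Ot(M^{1/3})$. The number of lanes is at most
$8k(1+\log_2M)$.
\end{proof}

\section{Efficient Implementation}\label{sec:implementation}

The algorithm adds the lanes and then switches off their starts one at a
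time.

\begin{theorem}\label{thm:network}
The closure of a set of sources in a comparator network with $M$ wires
can be computed deterministically in parallel time $\Ot(M^{1/3})$ with
polynomially many processors.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:cover}. Then apply Theorem~\ref{thm:removal} in
$\calN^*$, with $X_0$ equal to the given source set $X$, to each of the
$O(M^{1/3}\log M)$ starts in turn. The result is a schedule for $X$ that
contains the closure of $X$ in $\calN^*$, and hence equals it. Its
intersection with $W$ is the closure of $X$ in the given network.
\end{proof}

\begin{theorem}\label{thm:marriage}
The man-optimal stable matching of a market with strict preference lists
of total length $m$ can be computed deterministically in parallel time
$\Ot(m^{1/3})$ with polynomially many processors. For $n$ men and $n$
women, the time is $\Ot(n^{2/3})$.
\end{theorem}

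\begin{proof}
Constructing the associated network is fast, and it has at most $4m$
wires. Apply Theorem~\ref{thm:network} and Lemma~\ref{lem:encoding}. The
second statement follows from $m\le2n^2$.
\end{proof}

A better bound holds when few rounds are needed. Suppose that each side
is numbered from $1$ to $n$ and that every agent ranks his or her
acceptable partners by number. The stable matching is then the
lexicographically first maximal matching of the graph of acceptable
pairs. The gate of the pair $(i,j)$ is fed only by entries and by gates
of pairs with a smaller sum, so $O(n)$ rounds reach the closure. By
Lemma~\ref{lem:rounds}, this matching can be computed in parallel time
$\Ot(\sqrt n)$.

\begin{thebibliography}{99}\small

\bibitem{BDKY15}
I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin.
Disorder, entropy and harmonic functions.
\emph{Annals of Probability}, 43, 2015.

\bibitem{CH93}
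B.~Chen and P.~T. Harker.
A non-interior-point continuation method for linear complementarity
problems.
\emph{SIAM Journal on Matrix Analysis and Applications}, 14, 1993.

\bibitem{CMTV17}
M.~B. Cohen, A.~Madry, D.~Tsipras, and A.~Vladu.
Matrix scaling and balancing via box constrained Newton's method and
interior point methods.
In \emph{FOCS}, 2017.

\bibitem{CFL14}
S.~A. Cook, Y.~Filmus, and D.~T.~M. L\^e.
The complexity of the comparator circuit value problem.
\emph{ACM Transactions on Computation Theory}, 6, 2014.

\bibitem{TK95}
P.~de~la Torre and C.~P. Kruskal.
Fast parallel algorithms for all-sources lexicographic search and
path-algebra problems.
\emph{Journal of Algorithms}, 19, 1995.

\bibitem{DG85}
G.~Demange and D.~Gale.
The strategy structure of two-sided matching markets.
\emph{Econometrica}, 53, 1985.

\bibitem{DLP17b}
N.~O. Domani\c{c}, C.-K. Lam, and C.~G. Plaxton.
Group strategyproof Pareto-stable marriage with indifferences via the
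generalized assignment game.
arXiv:1707.01496, 2017.

\bibitem{DF81}
L.~E. Dubins and D.~A. Freedman.
Machiavelli and the Gale--Shapley algorithm.
\emph{American Mathematical Monthly}, 88, 1981.

\bibitem{EE17}
A.~Erdil and H.~Ergin.
Two-sided matching with indifferences.
\emph{Journal of Economic Theory}, 171, 2017.

\bibitem{FMP00}
T.~Feder, N.~Megiddo, and S.~A. Plotkin.
A sublinear parallel algorithm for stable matching.
\emph{Theoretical Computer Science}, 233, 2000.
Preliminary version in \emph{SODA}, 1994.

\bibitem{FKPS10}
P.~Flor\'een, P.~Kaski, V.~Polishchuk, and J.~Suomela.
Almost stable matchings by truncating the Gale--Shapley algorithm.
\emph{Algorithmica}, 58, 2010.

\bibitem{GS62}
D.~Gale and L.~S. Shapley.
College admissions and the stability of marriage.
\emph{American Mathematical Monthly}, 69, 1962.

\bibitem{GI89}
D.~Gusfield and R.~W. Irving.
\emph{The Stable Marriage Problem: Structure and Algorithms}.
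MIT Press, 1989.

\bibitem{IL86}
R.~W. Irving and P.~Leather.
The complexity of counting stable marriages.
\emph{SIAM Journal on Computing}, 15, 1986.

\bibitem{KR90}
R.~M. Karp and V.~Ramachandran.
Parallel algorithms for shared-memory machines.
In \emph{Handbook of Theoretical Computer Science, Volume A}.
Elsevier, 1990.

\bibitem{KS26}
Y.~Kawase and R.~Sato.
A weakly group strategy-proof and Pareto-stable matching mechanism with
two-sided indifferences under gross substitutes.
arXiv:2610.30807, 2026.

\bibitem{LMT01}
J.-L. Lions, Y.~Maday, and G.~Turinici.
R\'esolution d'EDP par un sch\'ema en temps ``parar\'eel''.
\emph{Comptes Rendus de l'Acad\'emie des Sciences, S\'erie I}, 332, 2001.

\bibitem{MS92}
E.~W. Mayr and A.~Subramanian.
The complexity of circuit value and network stability.
\emph{Journal of Computer and System Sciences}, 44, 1992.

\bibitem{MVV87}
K.~Mulmuley, U.~V. Vazirani, and V.~V. Vazirani.
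Matching is as easy as matrix inversion.
\emph{Combinatorica}, 7, 1987.

\bibitem{Sot11}
M.~Sotomayor.
The Pareto-stability concept is a natural solution concept for discrete
matching markets with indifferences.
\emph{International Journal of Game Theory}, 40, 2011.

\bibitem{Sub94}
A.~Subramanian.
A new approach to stable matching problems.
\emph{SIAM Journal on Computing}, 23, 1994.

\end{thebibliography}

\appendix

\section{Details of the Smooth Circuit}\label{app:refine}

\begin{proof}[Proof of Lemma~\ref{lem:refine}]
Write $\varphi=\varphi_1$ and $N=wT$. For each gate $g$, let $d_g^*$ be
the difference of its two inputs in the smooth circuit on $x$, and let
$\hat d_g$ be the difference of their estimates. Then $d_g^*$ lies in the
interval $D_g=[\hat d_g-\frac1{12},\hat d_g+\frac1{12}]$. Define
\[
\sigma_g=\varphi'(\hat d_g)\qquad\text{and}\qquad c_g=1-\sigma_g^2 .
\]
We have $1\ge c_g\ge(1+|\hat d_g|)^{-2}\ge N^{-O(1)}$. For real $d$, let
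$\bar d$ be the point of $D_g$ nearest to $d$, and define
\[
\rho_g(d)=\varphi(\bar d)-\sigma_g\bar d .
\]
For $d\in D_g$ we have $1+|d|\ge\frac{11}{12}(1+|\hat d_g|)$, and hence
\[
0\le\varphi''(d)=\frac2{(1+|d|)^3}\le\frac2{(1+|d|)^2}
\le2\Big(\frac{12}{11}\Big)^2c_g .
\]
It follows that $|\varphi'(d)-\sigma_g|\le\frac{24}{121}c_g\le c_g/5$ on
$D_g$. Thus, for all real $d$ and $d'$,
\begin{equation}\label{eq:lip}
|\rho_g(d)-\rho_g(d')|\le\frac{c_g}5\,|d-d'| .
\end{equation}

For a vector $r$ indexed by the gates, let $A(r)$ be the affine circuit
obtained by replacing $\varphi(d)$ with $\sigma_gd+r_g$ at each gate $g$.
Let $d_g(r)$ be the difference of the inputs of $g$ in $A(r)$ on input
$x$, and define
\[
\Theta(r)_g=\rho_g(d_g(r)).
\]
Put $r_g^*=\rho_g(d_g^*)=\varphi(d_g^*)-\sigma_gd_g^*$. By induction on
the layers, $A(r^*)$ has the same values on $x$ as the smooth circuit. In
particular, $\Theta(r^*)=r^*$.

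We use the norm $\|r\|=(\sum_gr_g^2/c_g)^{1/2}$, and we claim that
\begin{equation}\label{eq:contract}
\|\Theta(r)-r^*\|\le\tfrac12\|r-r^*\|\qquad\text{for every }r.
\end{equation}
Let $e=r-r^*$ and $\delta_g=d_g(r)-d_g^*$. The differences between the
values of $A(r)$ and those of $A(r^*)$ are the values of $A(e)$ on the
zero input. In that circuit, gate $g$ maps a pair $(a,b)$ with
$a-b=\delta_g$ to the pair
$\frac12\big(a+b\pm(\sigma_g\delta_g+e_g)\big)$. It therefore increases
the sum of the squares on the lines by
$\frac12\big((\sigma_g\delta_g+e_g)^2-\delta_g^2\big)$. This sum starts
at zero and is nonnegative at the end. With
$K=(\sum_gc_g\delta_g^2)^{1/2}$, we obtain
\[
K^2\le\sum_g\big(2|\delta_ge_g|+e_g^2\big)\le2K\|e\|+\|e\|^2,
\]
where the second inequality uses the Cauchy--Schwarz inequality and
$c_g\le1$. Hence $K\le(1+\sqrt2)\|e\|$. By~\eqref{eq:lip}, we have
$\|\Theta(r)-r^*\|\le K/5$, and~\eqref{eq:contract} follows.

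The algorithm starts with $r=0$ and applies $\Theta$ repeatedly, rounding
each coordinate to $O(\log N)$ bits after each application. Initially
$\|r-r^*\|\le N^{O(1)}$. Since $c_g\ge N^{-O(1)}$, we can choose the
precision so that each rounding moves $r$ by at most $1/(400T)$ in norm.
By~\eqref{eq:contract}, after $O(\log N)$ iterations we have
$\|r-r^*\|\le1/(100T)$, and so $|e_g|\le1/(100T)$ for every $g$. The
linear part of each layer of $A(e)$ is doubly stochastic, so a layer
increases the largest absolute value by at most $\max_g|e_g|/2$. Hence
the values of $A(r)$ on $x$ are within $\frac1{200}$ of those of the
smooth circuit. We round them to multiples of $\frac1{1000}$ and return
them.

Each iteration evaluates an affine circuit. This amounts to computing all
prefix products of $T$ rational matrices of order $w+1$, which is fast.
So the whole algorithm is fast.
\end{proof}

\section{Stable Marriage with Indifferences}\label{app:ties}

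We now let each agent have a weak order over the other side and the
option of staying single. The lists name the partners who are at least as
good as staying single, and $m$ is again their total length. A matching
is \emph{weakly stable} if nobody strictly prefers staying single to his
or her partner, and no man and woman both strictly prefer each other to
their assignments. It is \emph{Pareto-stable} if, in addition, no
matching makes every agent weakly better off and some agent strictly
better off. A mechanism is \emph{group strategyproof for the men} if no
nonempty set of men can all become strictly better off by misreporting.

The reductions below are known. The first is the special case of the
mechanism of~\cite{DLP17b} in which the men have no ties, and the second
is the Pareto improvement approach of Erdil and Ergin~\cite{EE17}. We
include the short arguments to make the parallel bounds self-contained.

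\begin{theorem}\label{thm:ties}
The following hold with polynomially many processors.
\begin{enumerate}
\item If the men have strict preferences, there is a Pareto-stable
mechanism that is group strategyproof for the men and runs in
deterministic parallel time $\Ot(m^{1/3})$.
\item For arbitrary weak preferences, a Pareto-stable matching can be
computed with high probability in parallel time $\Ot(m^{1/3})$.
\end{enumerate}
\end{theorem}

\begin{proof}
For the first part, give the men fixed distinct priorities. Break every
tie between men in favor of the higher priority, and rank staying single
last within its tie. Let $\mu$ be the matching given by
Theorem~\ref{thm:marriage} for the resulting strict market. It is weakly
stable. The tie-breaking does not depend on the men's reports, so the
mechanism is group strategyproof for the men~\cite{DF81}.

Suppose that a matching $\mu'\ne\mu$ makes everybody weakly better off.
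Let $i$ have the highest priority among the men with
$\mu'(i)\ne\mu(i)$. He strictly prefers $j=\mu'(i)$ to $\mu(i)$, so $j$
is a woman, and she weakly prefers $i$ to her assignment under $\mu$. The
pair $(i,j)$ does not block $\mu$ in the strict market. So $\mu$ matches
$j$ to a man $i'$ who is tied with $i$ and has higher priority. But then
$\mu'(i')\ne\mu(i')$, contrary to the choice of $i$.

For the second part, break all ties arbitrarily and use
Theorem~\ref{thm:marriage} to obtain a weakly stable matching $\mu$.
Represent each weak order by integer utilities between $0$ and $m$, with
utility $0$ for staying single. Among the matchings that leave nobody
worse off than $\mu$ does, let $\mu'$ maximize the total utility. No
matching Pareto-dominates $\mu'$. Any pair that blocks $\mu'$ also blocks
$\mu$, so $\mu'$ is weakly stable.

To find $\mu'$, keep only the pairs that are at least as good as $\mu$
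for both members. Give each such pair a weight equal to the sum of the
two utilities, plus a bonus of $2m^2+1$ for each member who has positive
utility under $\mu$. A matching of maximum weight covers all such agents,
because $\mu$ does and the total utility of any matching is at most
$2m^2$. It is therefore a valid choice of $\mu'$. The weights are
polynomially bounded, so this matching can be found with high probability
in polylogarithmic parallel time~\cite{MVV87}.
\end{proof}

\end{document}
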